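\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm d}

\title{The sharp arithmetic transition in frequency for arbitrary acceleration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every irrational frequency $\omega$, we show that the transition from singular continuous spectrum to Anderson localization occurs at $L(E)=\beta(\omega)$, with no restriction on Avila's acceleration. The result covers all trigonometric polynomials and all large analytic potentials of minimal period one, as well as a prevalent set of analytic potentials.
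\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the operators
\begin{equation}
(H_\theta\psi)_x=\psi_{x+1}+\psi_{x-1}+v(\theta+x\omega)\psi_x
\end{equation}
on $\ell^2(\Z)$, with a real analytic potential $v$ on $\T=\R/\Z$, a phase $\theta\in\T$ and an irrational frequency $\omega$. Let $L(E)$ be the Lyapunov exponent, $\|t\|:=\mathrm{dist}(t,\Z)$, and
\[
\beta=\beta(\omega):=\limsup_{k\to\infty}\frac1k\log\frac1{\|k\omega\|}.
\]
We say that $v$ has the \emph{sharp transition} if, for a.e.\ $\theta$,
\begin{itemize}
\item[(SC)] the spectrum of $H_\theta$ in $\{0<L<\beta\}$ is purely singular continuous;
\item[(AL)] the spectrum of $H_\theta$ in $\{L>\beta\}$ is pure point, and the corresponding eigenfunctions satisfy $\limsup_{|x|\to\infty}|x|^{-1}\log|\psi_x|\le-(L(E)-\beta)$.
\end{itemize}
Property (SC) holds for every analytic $v$, by the Ishii--Pastur theorem and the sharp Gordon lemma \cite{AYZ,Liu}. Whether (AL) extends beyond the cosine is known as the universality problem for the Aubry--Andr\'e--Jitomirskaya conjecture, see \cite{GJ,JK}.

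For the almost Mathieu operator, localization was proved by Jitomirskaya \cite{J} for Diophantine $\omega$, and by Avila--You--Zhou \cite{AYZ} and Jitomirskaya--Liu \cite{JL} whenever $L>\beta$. Han--Schlag \cite{HS1} and Han \cite{Ha} treated even analytic potentials at energies where Avila's acceleration $\kappa(E)$ equals one. Ge--Jitomirskaya \cite{GJ} obtained the transition for $\kappa(E)=1$ without evenness. Outside the analytic category, it is known for anti-Lipschitz monotone potentials \cite{JK}; see also \cite{JLS}.

For $\kappa(E)\ge2$, the available results require Diophantine frequencies. The theorem of Bourgain--Goldstein \cite{BG} applies wherever $L>0$, after an implicit null set of frequencies is discarded. At a fixed Diophantine frequency, Eliasson \cite{El} proved pure point spectrum, and Cao--Shi--Zhang \cite{CSZ} and Li--Wang--You--Zhou \cite{LWYZ} recently proved localization. These three results need the coupling to exceed a threshold that depends on $\omega$.

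Our theorem places no condition on the acceleration or on the frequency. Let $\cH_h$ be the Banach space of bounded holomorphic functions on $\{z\in\C/\Z:|\im z|<h\}$. We say that $v$ has \emph{minimal period one} if $v(\cdot+s)\not\equiv v$ for all $s\in\T\setminus\{0\}$.

\begin{theorem}\label{thm:main}
For every irrational $\omega$, the following potentials have the sharp transition.
\begin{enumerate}
\item Every real trigonometric polynomial of minimal period one.
\item Every $\lambda v$, where $v$ is real analytic of minimal period one and $\lambda>\lambda_0(v)$. The threshold $\lambda_0(v)$ does not depend on $\omega$.
\item For any $v_0\in\cH_h$ that is real on $\T$, almost every
\[
v_\xi(\theta):=v_0(\theta)+\sum_{k\ge1}k^{-2}e^{-2\pi hk}\big(\xi_k\cos2\pi k\theta+\xi_{-k}\sin 2\pi k\theta\big),
\]
where the $\xi_k$ are independent and uniformly distributed in $[-1,1]$.
\end{enumerate}
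\end{theorem}

\begin{remark}
If $v(\theta)=\tilde v(m\theta)$, then $H_\theta$ is the operator with potential $\tilde v$ and frequency $m\omega$. Hence (1) locates the transition for every nonconstant trigonometric polynomial: it occurs at $L=\beta(m\omega)$, where $1/m$ is the minimal period. Part (3) says that the sharp transition is prevalent among analytic potentials.
\end{remark}

\begin{remark}
For an arbitrary analytic $v$, the proof gives (AL) near every energy that \emph{splits} in the sense of Sec.~\ref{sec:acc}. This includes all energies with $L>0$ and $\kappa=1$. We do not know whether minimal period one always implies splitting. We make no claim when $L=\beta$, and our full measure set of phases is not described arithmetically.
\end{remark}

We start from the idea by which Han and Schlag \cite{HS2} proved H\"older continuity of the density of states for Liouville frequencies. The acceleration controls the Riesz mass, or the number of zeros, of the transfer matrices (see also \cite{HS1}), and the arithmetic loss in the large deviation estimate comes from the Fourier modes at multiples of one continued fraction denominator. We use this at complex phases and energies, on the scales where the loss is negligible.

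The main new step, Theorem \ref{thm:DR}, eliminates double resonances without moving $\omega$. A double resonance that occurs for a non-negligible set of real energies is continued, by subharmonicity, to a complex energy at which the zero count forbids it. The subharmonic function we use is a relative of the resultants in \cite{El,GS3}, and the continuation is in the spirit of Gonchar's quasi-analyticity theorems for rational approximation. The remaining resonances, caused by the frequency, are handled by a Wronskian identity. Wronskians were used in the opposite direction, to exclude eigenvalues, in \cite{Liu}. The overall localization scheme is that of \cite{BG}, and the Sard-type argument in Lemma \ref{lem:slope} goes back to \cite{GS2,GS3}.

We write $B_r(\zeta)$ for an open disc, $[x]$ for the integer part and $\mes$ for Lebesgue measure. The constants $c,C>0$ may change from line to line. As (AL) is vacuous when $\beta=\infty$, we assume $\beta<\infty$.

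Sec.~2 collects background. In Sec.~3 we deduce Theorem \ref{thm:main} from three statements proved later: a lemma on splitting (Sec.~4), the elimination of double resonances (Sec.~5 and 6), and a large deviation estimate (Sec.~7).

\section{Preliminaries}

\subsection{Continued fractions}
The denominators $q_j$ of the convergents $p_j/q_j$ of $\omega$ grow at least exponentially, and
\begin{equation}\label{eq:cf}
\frac1{2q_{j+1}}<\|q_j\omega\|<\frac1{q_{j+1}},\qquad \|k\omega\|\ge\|q_j\omega\|\quad\text{for }0<|k|<q_{j+1}.
\end{equation}
Moreover $\beta=\limsup q_j^{-1}\log q_{j+1}$. Fix $C_\omega$ with $\|k\omega\|\ge e^{-C_\omega|k|}$ for $k\ne0$. We measure the Liouville character of $\omega$ at length $N$ by
\[
b(N):=\max_{1\le k\le N}\frac1k\log^+\frac1{N\|k\omega\|}.
\]
Only $k>C_\omega^{-1}\log N$ contribute to this maximum. It follows that
\begin{equation}\label{eq:b}
b(Q)\le b(N)+C_\omega\frac{\log(N/Q)}{\log Q}\qquad\text{for }2\le Q\le N.
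\end{equation}

\subsection{Cocycles and Lyapunov exponents}
For $V\in\cH_h$, not necessarily real, put
\[
A(z)=\begin{pmatrix}V(z)&-1\\1&0\end{pmatrix},\qquad M_n(z,V)=A(z+(n-1)\omega)\cdots A(z),\qquad u_n=\frac1n\log\|M_n\|,
\]
and $L(V,y)=\inf_n\int_\T u_n(\theta+iy,V)\dd\theta$. Thus $L(E)=L(E-v,0)$. The function $L(V,y)$ is jointly continuous \cite{BJ,AJS}.

The following estimates are uniform for $V$ in a compact set and $|\im z|\le Y<h$; here $L=L(V,\im z)$. By continuity and unique ergodicity (see \cite[Corollary 3]{BJ}), for every $\delta>0$,
\begin{equation}\label{eq:upper}
\|M_n(z,V)\|\le C_\delta e^{n(L+\delta)}.
\end{equation}
If $\tilde M_n$ is obtained by changing each $V(z+k\omega)$ by at most $\eta\le1/n$, then expanding the product gives
\begin{equation}\label{eq:pert}
\|\tilde M_n-M_n\|\le\eta\, e^{n(L+o(1))}.
\end{equation}
Also,
\begin{equation}\label{eq:shift}
0\le u_n\le C_0,\qquad |u_n(z+\omega,V)-u_n(z,V)|\le C_0/n.
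\end{equation}
We call $z$ \emph{$(n,\e)$-singular} for $V$ if $u_n(z,V)\le L(V,\im z)-\e$.

\subsection{Acceleration and turning points}\label{sec:acc}
We use the following results of Avila \cite{Av}. The function $y\mapsto L(V,y)$ is convex and piecewise affine, with slopes in $2\pi\Z$. We call $y$ a \emph{turning point} of multiplicity $d\ge1$ if the slope jumps by $2\pi d$ at $y$, and \emph{simple} if $d=1$. If $L(V,y)>0$, then the cocycle on the line $\im z=y$ is uniformly hyperbolic if and only if $y$ is not a turning point. In particular, for $0<Y<h$ the set
\[
\cU_Y:=\{V\in\cH_h:\ L(V,y)>0\text{ for }|y|\le Y,\text{ and }\pm Y\text{ are not turning points}\}
\]
is open.

Let $v$ be real. For real $E$, the function $L(E-v,\cdot)$ is even, and its right slope at $0$ is $2\pi\kappa(E)$. For $E\notin\R$ it is positive and constant near $0$, because the multiplier along the unstable direction is a Weyl function, which takes values in a half-plane and so has winding number zero. By convexity, in both cases
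\begin{equation}\label{eq:min}
L(E-v,y)\ge L(E).
\end{equation}

We say that $E_0\in\R$ \emph{splits} for $v$ if there are $Y$, a connected open set $\Omega\subset\C$ containing $E_0$, and $E_*\in\Omega$ such that $E-v\in\cU_Y$ for all $E\in\Omega$, and all turning points of $E_*-v$ in $(-Y,Y)$ are simple.

\subsection{The avalanche principle}
Let $A_1,\dots,A_p\in\mathrm{SL}(2,\C)$ satisfy $\|A_i\|\ge\mu>p$ and $\|A_{i+1}\|\|A_i\|<\mu^{1/2}\|A_{i+1}A_i\|$. Then, by \cite{GS1,GS2},
\begin{equation}\label{eq:AP}
\log\|A_p\cdots A_1\|=\sum_{i=1}^{p-1}\log\|A_{i+1}A_i\|-\sum_{i=2}^{p-1}\log\|A_i\|+O(p/\mu).
\end{equation}

\subsection{The density of states}
Let $\mu_\theta$ be the mean of the spectral measures of $\delta_0$ and $\delta_{-1}$, and let $\cN_v=\int_\T\mu_\theta\dd\theta$. The Thouless formula reads $L(E)=\int\log|E-E'|\dd\cN_v(E')$. By Shnol's theorem, $\mu_\theta$-a.e.\ $E$ has a \emph{generalized eigenfunction}, that is, a real solution of $H_\theta\psi=E\psi$ with $\psi_0^2+\psi_{-1}^2=1$ and $|\psi_x|\le C_\psi(1+|x|)$.

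\begin{lemma}\label{lem:DOS}
Let $L\ge\gamma>0$ on $[E_1-\sqrt r,E_1+\sqrt r]$, where $0<r<1/2$. If $\operatorname{Re}\zeta=E_1$, then
\[
\int\log^+\frac r{|E-\zeta|}\dd\cN_v(E)\le C\Big(\log\frac1r\Big)^{-c}.
\]
The constants depend only on $\gamma,\omega,h$ and on bounds for $|E_1|$ and $\|v\|_{\cH_h}$.
\end{lemma}
\begin{proof}
By \cite[Proposition 9 and the estimate following it]{BJ}, on this interval we have $|L(E)-L(E_1)|\le C^{q_j}|E-E_1|+2e^{-cq_j}$ for all large $j$. Take the largest $j$ with $C^{q_j}\le r^{-1/4}$. Then $e^{C_\omega q_j}\ge q_{j+1}\ge c\log(1/r)$, so $|L(E)-L(E_1)|\le C(\log\frac1r)^{-c}$. By the Thouless formula, the integral in the lemma is at most $L(E_1+ir)-L(E_1)$, and $L(E_1+ir)$ is the Poisson integral of $L|_\R$. The region $|E-E_1|>\sqrt r$ contributes $O(\sqrt r)$.
\end{proof}

\section{Anderson localization}
The first ingredient is a form of the large deviation estimate of \cite{HS2} in which $b$ takes the place of $\beta$.

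\begin{theorem}\label{thm:LDT}
Let $\cK\subset\cH_h$ be compact and $Y<h$. There is $C$ such that for $0<\delta<1/3$, $n\ge n_0(\delta)$, $V\in\cK$ and $|y|\le Y$,
\[
\mes\big\{\theta:\ u_n(\theta+iy,V)<L(V,y)-C\big(b([\delta n])+\delta\big)\big\}\le e^{-\delta^2n/2}.
\]
\end{theorem}

Consider a sequence of triples $(N,K,t)\in\mathbb N\times(1,\infty)\times\T$, whose index we suppress. ``Eventually'' means for all but finitely many terms. The sequence is \emph{admissible} if
\[
N\to\infty,\qquad b(N)\to0,\qquad \log\log N=o(\log K),\qquad\log K=o(\log N),
\]
and eventually
\begin{equation}\label{eq:adm}
\|k\omega\|\ge e^{-N/K}\quad(0<|k|\le4N),\qquad \|t+k\omega\|\ge e^{-N/K}\quad(|k|\le4N).
\end{equation}
By Theorem \ref{thm:LDT} and \eqref{eq:b}, for every $\e>0$ there is $c(\e)>0$ such that, along any admissible sequence, eventually
\begin{equation}\label{eq:LDT}
\mes\{\theta:\ \theta+iy\text{ is $(n,\e)$-singular for }V\}<e^{-c(\e)n}
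\end{equation}
for all $N/\sqrt K\le n\le3N$, $V\in\cK$ and $|y|\le Y$. An estimate that holds eventually along every admissible sequence is uniform over finitely many choices of each term, since one can select the worst choice.

For an interval $J$, let $R_v(N,t,\e)$ be the set of $E\in J$ for which there is $\theta\in\T$ such that both $\theta$ and $\theta+t$ are $(N,\e)$-singular for $E-v$.

\begin{theorem}\label{thm:DR}
Let $E_0\in\R$, and assume one of the following:
\begin{itemize}
\item[(a)] $\PP$ is the Dirac mass at a potential for which $E_0$ splits;
\item[(b)] $L(E_0-v_{\xi^0},0)>0$, and $\PP$ is the law of $v_\xi$ restricted to a sufficiently small neighborhood of $v_{\xi^0}$.
\end{itemize}
Let $J$ be a sufficiently small compact interval centered at $E_0$. Then for every $\e>0$ there is $c>0$ such that, along any admissible sequence, eventually
\[
\int\cN_v\big(R_v(N,t,\e)\big)\dd\PP(v)\le K^{-c}.
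\]
\end{theorem}

\begin{lemma}\label{lem:split}
For the potentials in Theorem \ref{thm:main}(1) and (2), every $E_0$ in the spectrum with $L(E_0)>0$ splits. In case (1), one can take $\Omega$ to contain any given compact interval on which $L>0$, and $Y$ arbitrarily large.
\end{lemma}

\subsection*{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:split} and a countable covering, it is enough to prove (AL) in $J$ for $\PP$-a.e.\ $v$, where $\PP$ and $J$ are as in Theorem \ref{thm:DR} and $L-\beta$ is bounded below by a positive constant. Let $\e$ be less than one tenth of this constant and less than $1/10$. We shall show that for $\PP$-a.e.\ $v$, a.e.\ $\theta$ and $\mu_\theta$-a.e.\ $E\in J$, every generalized eigenfunction satisfies
\begin{equation}\label{eq:goal}
|\psi_x|\le e^{-(L(E)-\beta-6\e)|x|}\qquad\text{for large }|x|.
\end{equation}
Then $\mu_\theta|_J$ is pure point. Every eigenvalue is an atom of $\mu_\theta$, so (AL) follows on letting $\e\to0$ along a sequence.

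\smallskip
\emph{Step 1: removing double resonances.}
Let $P(x)=e^{\sqrt{\log x}}$ and $s_j=q_j/P(q_j)$. Call a power of two $n$ \emph{tame} if
\begin{equation}\label{eq:tame}
\max(q_j/8,\ q_{j+1}e^{-s_j})\le n<q_{j+1}/4\quad\text{for some }j.
\end{equation}
We use two families of parameters, indexed by the large $j$ and by the large tame $n$:
\begin{align}
X&=q_j/2,& N&=[q_j/P(q_j)^2],& K&=\exp\big((\log q_j)^{3/4}\big),\label{eq:test1}\\
X&=2n,& N&=[n/\log n],& K&=P(n)^{1/2}.\label{eq:test2}
\end{align}
In both families, the triples $(2N,K,x\omega)$ with integers $10N\le x\le X$ are admissible. For \eqref{eq:test1}, condition \eqref{eq:adm} involves only multiples $k\omega$ with $0<|k|<q_j$, and these satisfy $\|k\omega\|\ge1/(2q_j)$. The same bound gives $b(q_j-1)\to0$. For \eqref{eq:test2}, only $0<|k|<q_{j+1}$ occur, and $\|k\omega\|\ge e^{-s_j}/(2n)$ with $s_j\le8n/P(n)$. Since also $n\|k\omega\|\ge1/16$ for $0<k<q_j$, we have $b(n)\le s_j/q_j+C/\log n\to0$. In both cases $b(2N)\to0$ by \eqref{eq:b}.

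Let $\mathcal E(X,N)$ be the union of the sets $R_v(2N,x\omega,\e)$ over $10N\le|x|\le X$. By symmetry and \eqref{eq:shift}, it is covered by $CX/N$ sets $R_v(2N,x\omega,\e/2)$ with $10N\le x\le X$. Theorem \ref{thm:DR} gives
\[
\int\cN_v(\mathcal E(X,N))\dd\PP\le C(X/N)K^{-c},
\]
which is summable over both families. Hence for $\PP$-a.e.\ $v$, a.e.\ $\theta$ and $\mu_\theta$-a.e.\ $E\in J$, the energy $E$ lies in only finitely many $\mathcal E(X,N)$. From now on $v,\theta,E$ are of this kind, $\psi$ is a generalized eigenfunction, $N$ is large, $L=L(E)$ and $L'=L-4\e$.

\smallskip
\emph{Step 2: good sites.}
Call $x$ \emph{good} if $\theta+(x-N)\omega$ is not $(2N,\e)$-singular for $E-v$. Up to sign, the entries of $M_{2N}$ are Dirichlet determinants. So a good site has a box $\Lambda(x)=[x_-,x_+]$, with $x-x_-\in\{N-1,N\}$ and $x_+-x\in\{N-2,N-1\}$, on which $|\det(H_\theta-E)|\ge\frac12e^{2N(L-\e)}$. By Cramer's rule and \eqref{eq:upper}, any solution $\phi$ of the eigenvalue equation on $\Lambda(x)$ satisfies
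\begin{equation}\label{eq:box}
|\phi_y|\le e^{3\e N}\big(e^{-L(y-x_-)}|\phi_{x_--1}|+e^{-L(x_+-y)}|\phi_{x_++1}|\big),\qquad y\in\Lambda(x).
\end{equation}
By \eqref{eq:pert}, this stays true if the numbers $E-v(\theta+y\omega)$ are changed by at most $e^{-N}$. In particular $|\phi_x|\le e^{-L'(N+1)}\max(|\phi_{x_--1}|,|\phi_{x_++1}|)$. If all sites of an interval $S$ are good, iteration gives
\begin{equation}\label{eq:iter}
|\phi_x|\le\max\big\{e^{-L'|x-x'|}|\phi_{x'}|:\ x'\notin S,\ \mathrm{dist}(x',S)\le N+1\big\},\qquad x\in S.
\end{equation}

The site $0$ is not good, because \eqref{eq:box} would contradict $\psi_0^2+\psi_{-1}^2=1$. As $E\notin\mathcal E(X,N)$, all sites with $10N\le|x|\le X$ are good. For the family \eqref{eq:test2}, we conclude from \eqref{eq:iter} that
\begin{equation}\label{eq:tamedecay}
|\psi_x|\le e^{-(L-5\e)|x|}\qquad\text{if $n$ is tame and }n/2<|x|\le n.
\end{equation}

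In the next two steps we use \eqref{eq:test1}, and write $q=q_j$, $q'=q_{j+1}$, $s=s_j$. Note that $\log q=o(N)$, $N=o(s)$ and $s=o(q)$. We shall compare $\psi$ with real solutions $\phi$ of the equation in which $v(\theta+x\omega)-E$ is increased by some $\eta_x$. The Wronskian $W_x=\psi_x\phi_{x-1}-\psi_{x-1}\phi_x$ obeys
\begin{equation}\label{eq:W}
W_{x+1}-W_x=\eta_x\psi_x\phi_x.
\end{equation}
If $|\phi_0|,|\phi_{-1}|\le1$ and $|W_0|,|\eta_x|\le\eta\le1$, then the recursion shows that
\begin{equation}\label{eq:prop}
|\phi_x-\alpha\psi_x|\le\eta\, C^{|x|+1},\qquad\text{where }\alpha=\phi_0\psi_0+\phi_{-1}\psi_{-1}.
\end{equation}

\smallskip
\emph{Step 3: the slope of the eigenvalue.}

\begin{lemma}\label{lem:slope}
If $\theta$ lies outside a null set that does not depend on $E$ or $\psi$, then for all large $j$
\[
\Big|\sum_{|x|\le q/4}v'(\theta+x\omega)\psi_x^2\Big|\ge e^{-2N}.
\]
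\end{lemma}
\begin{proof}
Let $\tilde v$ be the Fourier truncation of $v$ at degree $q^2$, so that $\|v-\tilde v\|_{C^1}\le e^{-cq^2}$, and let $\tilde H_\theta$ be the corresponding operator. For an interval $\Lambda\subset[-q,q]$, the eigenvalues $E_i^\Lambda(\theta)$ of $\tilde H_\theta|_\Lambda$ are simple, so their graphs are disjoint analytic curves. Let $Z$ be the set of all values $E_i^\Lambda(\theta)$ taken at points where $|\partial_\theta E_i^\Lambda|\le e^{-N}$. With $f=\det(\tilde H_\theta|_\Lambda-E)$, the set $\{f=0,\ |\partial_\theta f|\le e^{-N}|\partial_Ef|\}$ is semi-algebraic in $(\cos2\pi\theta,\sin2\pi\theta,E)$, of degree at most $Cq^3$. It has at most $q^C$ components \cite{Mi}, and $E$ varies by at most $e^{-N}$ on each. Thus $Z$ is covered by $q^C$ intervals of length $e^{-N}$.

If $\mathrm{dist}(E,Z)\le e^{-N}$, then $E$ is within $3e^{-N}$ of one of $q^C$ fixed points $E'\in J$. Since $0$ is not good, \eqref{eq:pert} shows that $\theta-N\omega$ is $(2N,\e/2)$-singular for $E'-v$. By \eqref{eq:LDT}, this confines $\theta$ to a set of measure at most $q^Ce^{-cN}$, which is summable in $j$. So we may assume $\mathrm{dist}(E,Z)>e^{-N}$.

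Let $Q=[q/5]$, and let $\Lambda$ be the smallest interval containing $\Lambda(Q)$ and $\Lambda(-Q)$. By \eqref{eq:iter}, $|\psi_x|\le e^{CN-L'|x|}$ for $|x|\le q/4$. Hence $\tilde H_\theta|_\Lambda$ has an eigenvalue $\tilde E$ with $|\tilde E-E|\le e^{-cq}$, and $\tilde E\notin Z$. Let $\phi$ be its real unit eigenvector, extended by zero. Apply \eqref{eq:box} in $\Lambda(x)\subset\Lambda$ when $10N\le|x|\le Q$, and in $\Lambda(\pm Q)$ when $|x|>Q$; in the latter case the outer boundary term vanishes. Iteration yields $|\phi_x|\le e^{CN-L'|x|}$.

Summing \eqref{eq:W} from $0$ to the right end of $\Lambda$ gives $|W_0|\le e^{-cq}$. Use \eqref{eq:prop} for $|x|\le c'q$, with $c'$ small, and the decay of $\phi$ and $\psi$ elsewhere. We obtain $\|\phi-\alpha\psi\|_{\ell^2(\Lambda)}\le e^{-cq}$ with $|\alpha|\le1$. By first order perturbation theory,
\[
e^{-N}<|\partial_\theta\tilde E|=\Big|\sum_{x\in\Lambda}\tilde v'(\theta+x\omega)\phi_x^2\Big|\le\Big|\sum_{|x|\le q/4}v'(\theta+x\omega)\psi_x^2\Big|+e^{-cq}.\qedhere
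\]
\end{proof}

\emph{Step 4: frequency resonances.} This is the only step that needs $L>\beta$ rather than $L>0$.

\begin{lemma}\label{lem:window}
For $\theta$ as in Lemma \ref{lem:slope} and large $j$, the bound \eqref{eq:goal} holds for $q/8\le|x|\le q'e^{-s}$.
\end{lemma}
\begin{proof}
We may assume $q/8\le q'e^{-s}$. Let $\Delta=q\omega-p_j$ and $\ell_*=40q'e^{-s}/q$. For $|\ell|\le\ell_*+1$ we have $|\ell\Delta|\le e^{-s}$. Therefore \eqref{eq:box} also holds in the translated boxes $\ell q+\Lambda(x)$, $10N\le|x|\le q/2$. Put $r_\ell=\max_{|x|\le10N}|\psi_{\ell q+x}|$. By \eqref{eq:iter}, if $|\ell|,|\ell+1|\le\ell_*+1$, then
\begin{equation}\label{eq:between}
|\psi_{\ell q+x}|\le e^{CN}\big(e^{-L'x}r_\ell+e^{-L'(q-x)}r_{\ell+1}\big),\qquad0\le x\le q.
\end{equation}
In particular $|\psi_x|\le e^{CN-L'|x|}$ for $|x|\le q/2+1$. We claim that
\begin{equation}\label{eq:claim}
r_\ell\le e^{-(L'-\beta-\e)q}\max(r_{\ell-1},r_{\ell+1}),\qquad0<|\ell|\le\ell_*.
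\end{equation}

Suppose this fails for some $\ell$, and set $\phi_x=\psi_{\ell q+x}/r_\ell$. By \eqref{eq:between}, $|\phi_x|\le e^{CN}(e^{-L'|x|}+e^{L'|x|-(\beta+\e)q})$ for $|x|\le q/2+1$. Hence, in this range,
\begin{equation}\label{eq:product}
|\psi_x\phi_{x'}|\le e^{CN}\big(e^{-2L'|x|}+e^{-(\beta+\e)q}\big)\qquad\text{if }|x-x'|\le1.
\end{equation}
Now \eqref{eq:W} holds with
\[
\eta_x=v(\theta+x\omega+\ell\Delta)-v(\theta+x\omega)=\ell\Delta\,v'(\theta+x\omega)+O(\ell^2\Delta^2).
\]
Sum \eqref{eq:W} over $|x|\le q/2$. Since $L'>\beta+\e$, the two boundary Wronskians are at most $e^{CN-(\beta+\e)q}$. On the other hand $|\ell\Delta|\ge1/(2q')\ge e^{-(\beta+\e/2)q}$. Dividing by $\ell\Delta$, we find
\[
\Big|\sum_{|x|\le q/2}v'(\theta+x\omega)\psi_x\phi_x\Big|\le e^{CN}(e^{-\e q/2}+e^{-s})\le e^{-s/2}.
\]
Summing \eqref{eq:W} over $0\le x\le q/2$ gives $|W_0|\le e^{-s/2}$. By \eqref{eq:prop}, $|\phi_x-\alpha\psi_x|\le e^{-s/4}$ for $|x|\le cs$. Since $\max_{|x|\le10N}|\phi_x|=1$, this forces $|\alpha|\ge e^{-CN}$. Estimating the terms with $|x|>cs$ by \eqref{eq:product} and the decay of $\psi$, we arrive at
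\[
\Big|\sum_{|x|\le q/4}v'(\theta+x\omega)\psi_x^2\Big|\le e^{CN-cs}.
\]
This contradicts Lemma \ref{lem:slope} and proves \eqref{eq:claim}.

If $2|\ell|\le\ell_*$, we can apply \eqref{eq:claim} $|\ell|$ times and obtain $r_\ell\le CC_\psi(|\ell|+1)q\,e^{-(L'-\beta-\e)|\ell|q}$. Inserting this in \eqref{eq:between} proves the lemma, because $N=o(q)$.
\end{proof}

Finally, given a large $|x|$, choose $j$ with $q_j/8\le|x|<q_{j+1}/8$. If $|x|\le q_{j+1}e^{-s_j}$, Lemma \ref{lem:window} applies. Otherwise the power of two $n$ with $n/2<|x|\le n$ satisfies \eqref{eq:tame}, and \eqref{eq:tamedecay} applies. This proves \eqref{eq:goal}. \qed

\section{Simple turning points}
Here we prove Lemma \ref{lem:split}. Suppose that $|V|>2$ on the line $\im z=y$. Near this line, the continued fraction $m(z)=V(z)-1/m(z-\omega)$ converges to a holomorphic function with $|m|>1$, and $L(V,y)=\int\log|m(\theta+iy)|\dd\theta$. Since $|m-V|<1$, the functions $m$ and $V$ have the same winding number. By the argument principle:
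\begin{itemize}
\item[$(*)$] Such a $y$ is not a turning point. Between two such lines, the total multiplicity of the turning points equals the number of zeros of $V$.
\end{itemize}
Also, if $D$ is a disc containing a real $E_0$ with $L(E_0)>0$, then $D\cap\{L>0\}$ is connected, because it contains $D\setminus\R$ and a neighborhood of $E_0$. We take $\Omega$ of this form. By \eqref{eq:min} and $(*)$, it suffices to arrange that $|E-v|>2$ on $\im z=\pm Y$ for all $E\in D$, and that for some $E_*\in D\setminus\R$ the zeros of $E_*-v$ in the strip are simple and separated by horizontal lines on which $|E_*-v|>2$.

\subsection{Trigonometric polynomials}
Regard $v=\sum_{|k|\le d}c_kw^k$, $c_d\ne0$, as a function of $w=e^{2\pi iz}$. For large $E=\zeta^d$, the equation $v(w)=E$ has $d$ large and $d$ small roots. The large ones are $\chi(\mu\zeta)$ with $\mu^d=1$, where
\[
\chi(\zeta)=c_d^{-1/d}\zeta\exp\Big(\sum_{n\ge1}a_n\zeta^{-n}\Big)
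\]
is the inverse of a branch of $v^{1/d}$ near infinity. For distinct $d$-th roots of unity $\mu,\mu'$,
\[
\frac{\chi(\mu\zeta)}{\chi(\mu'\zeta)}=\frac\mu{\mu'}\exp\Big(\sum_{n\ge1}a_n\big(\mu^{-n}-(\mu')^{-n}\big)\zeta^{-n}\Big).
\]
Some term with $n<d$ is nonzero. Otherwise, taking $w=\chi(\mu'\zeta)$, we would have $v(w)=v(\mu w/\mu')+O(1)$ as $w\to\infty$. Then $c_k((\mu/\mu')^k-1)=0$ for $k\ge1$, and hence for all $k$ since $v$ is real. This contradicts minimal period one.

Consequently, as $\zeta\to\infty$ along any ray outside a finite set, the moduli of the large roots differ pairwise by at least $c|\zeta|^{2-d}$. The roots themselves are at least $c|\zeta|$ apart. On a circle midway between two consecutive moduli, factoring $v-E$ therefore gives
\[
|v(w)-E|\ge c|\zeta|^{d-1}|\zeta|^{2-d}=c|\zeta|>2.
\]
The small roots are treated in the same way after replacing $w$ by $1/w$, and the unit circle separates the two groups. This provides $E_*$. Now take $D$ to be any large disc, and then $Y$ sufficiently large.

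\subsection{Large coupling}
For $\lambda>2$, the spectrum for the potential $\lambda v$ lies in $\lambda I$, where $I=[\min v-1,\max v+1]$. Given $a_0\in I$, choose $Y$ and a disc $D_0$ centered at $a_0$ such that $|v-a|\ge c$ on $\im z=\pm Y$ for all $a\in D_0$. Near a non-real regular value in $D_0$, the zeros of $v-a$ in the strip are holomorphic functions $z_i(a)$. If $\im(z_i-z_j)\equiv0$ with $i\neq j$, then $z_i-z_j$ is a nonzero constant in $\T$ and is a period of $v$, which is excluded. So for some $a_*\in D_0\setminus\R$ the zeros are simple and have distinct imaginary parts. For large $\lambda$, the disc $D=\lambda D_0$ and the energy $E_*=\lambda a_*$ have the required properties. Finitely many discs $D_0$ cover $I$, and none of these choices involves $\omega$. \qed

\begin{remark}
If $L(E_0)>0$ and $\kappa(E_0)=1$, take $Y$ small. For non-real $E_*$ close to $E_0$, the slopes of $L(E_*-v,\cdot)$ at $-Y,0,Y$ are $-2\pi,0,2\pi$. Hence $E_0$ splits.
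\end{remark}

\section{Zeros of the transfer matrices}
In this section and in Sec.~\ref{sec:cont}, we fix a compact set $\cK\subset\cU_Y$ and an admissible sequence. A \emph{scale} is an integer in $[N/\sqrt K,N]$. All statements hold eventually, uniformly in the scales, in $V\in\cK$ and in $|\im z|\le Y$. The constants do not depend on the sequence. Let $\gamma>0$ be the minimum of $L$ on $\cK\times[-Y,Y]$, and let $d\ge1$ bound the total multiplicity of the turning points in $(-Y,Y)$ for $V\in\cK$.

\subsection{Counting zeros}
Let $V_1\in\cK$ and $\tau>0$. Choose $-Y=y_0<y_1<\dots<y_{i_0}=Y$, none of them a turning point of $V_1$, so that each $(y_{i-1},y_i)$ contains at most one turning point of $V_1$. Let $d_i$ be its multiplicity, with $d_i=0$ if there is none. We may assume that $L$ oscillates by at most $\tau$ on each $\mathcal O\times[y_{i-1},y_i]$, where $\mathcal O$ is a small neighborhood of $V_1$ in $\cK$.

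On the lines $\im z=y_i$ the cocycle of $V_1$ is uniformly hyperbolic. Its invariant directions are analytic, so they trace a compact null set in $\C P^1$. Choose unit vectors $\mathbf a_\nu,\mathbf b_\nu\in\C^2$, $1\le\nu\le13$, so that on these lines $\mathbf a_\nu$ is never a stable direction and $\mathbf b_\nu^T$ never annihilates an unstable one. For a generic choice, any four of the matrices $\mathbf a_\nu\mathbf b_\nu^T$ are linearly independent. Put
\[
F_n^\nu(z,V)=\mathbf b_\nu^TM_n(z,V)\mathbf a_\nu.
\]
Then $\|M_n\|$ is comparable to the maximum of any four of the $|F_n^\nu|$.

After shrinking $\mathcal O$, uniform hyperbolicity and unique ergodicity give $\frac1n\log|F_n^\nu(z,V)|\to L(V,\im z)$, uniformly for $V\in\mathcal O$ and $z$ in a fixed neighborhood of the lines. This neighborhood therefore contains no zeros and, for fixed $\e$, no singular points. The slopes of $L$ at the $y_i$ are constant on $\mathcal O$. So by Jensen's formula, as in \cite{HS1},
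\begin{equation}\label{eq:count}
F_n^\nu(\cdot,V)\text{ has }(d_i+o(1))n\text{ zeros in }S_i:=\{y_{i-1}<\im z<y_i\},\qquad V\in\mathcal O.
\end{equation}
We call these data a \emph{$\tau$-chart} centered at $V_1$. Finitely many $\tau$-charts cover $\cK$.

\begin{lemma}\label{lem:zero}
For each $\e>0$ there is $c_1(\e)>0$, independent of the chart, with the following property. If $N/\sqrt K\le n\le3N$ and $z$ is $(n,\e)$-singular for $V\in\mathcal O$, then at least ten of the functions $F_n^\nu(\cdot,V)$ vanish within distance $e^{-c_1n}$ of $z$.
\end{lemma}
\begin{proof}
Let $c_1=c(\e/5)$ be the constant in \eqref{eq:LDT}, $r=e^{-c_1n}$ and $L=L(V,\im z)$. Suppose that four of the functions have no zero in $B_r(z)$. For each of them, $L+\e/10-\frac1n\log|F_n^\nu|$ is harmonic in $B_r(z)$, positive by \eqref{eq:upper}, and at least $\e$ at $z$. By Harnack's inequality it is at least $\e/3$ in $B_{r/2}(z)$. Hence $u_n\le L-\e/5$ on a horizontal segment of length $r$, contrary to \eqref{eq:LDT}.
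\end{proof}

\subsection{Counting singular points}
Call $z,z'$ \emph{$n$-related} if $\mathrm{dist}(z-z'-k\omega,\Z)<e^{-N/K}$ for some $|k|\le2n$.

\begin{lemma}\label{lem:strings}
Let $\e>0$ and let $n$ be a scale. Each $V\in\cK$ has at most $2d$ singular points of type $(n,\e)$ no two of which are $n$-related. If all turning points of a fixed $V_*\in\cK$ in $(-Y,Y)$ are simple, then any two $(n,\e)$-singular points of $V_*$ with the same imaginary part are $n$-related.
\end{lemma}
\begin{proof}
Work in a chart, and let $z_1,\dots,z_p\in S_i$ be $(n,\e)$-singular and pairwise unrelated. By submultiplicativity and \eqref{eq:upper}, the $2np$ points $z_l-k\omega$, $0\le k<2n$, are $(3n,\e/4)$-singular. By \eqref{eq:adm}, they are $e^{-N/K}$-separated. As $n\ge N/\sqrt K$, the discs provided by Lemma \ref{lem:zero} are disjoint. Comparing with \eqref{eq:count} at length $3n$, we get
\[
10\cdot2np\le13\cdot3n\,(d_i+o(1)).
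\]
Thus $p\le2d_i$, and $p\le1$ if $d_i\le1$. For the second claim, use a chart centered at $V_*$.
\end{proof}

Next we convert a weak singularity into one of fixed strength at a smaller scale.

\begin{lemma}\label{lem:conc}
For each $\e>0$ there is $\sigma(\e)\in(0,1/2)$ with the following property. If $n$ and $m=2[\sigma n/2]$ are scales and $z$ is $(n,\e)$-singular, then $z+k\omega$ is $(m,\gamma/10)$-singular for some $0\le k\le n$.
\end{lemma}
\begin{proof}
Suppose not. Let $l=m/2$, $p=[n/l]$, $A_i=M_l(z+(i-1)l\omega,V)$ and $L=L(V,\im z)$. Then $\|A_{i+1}A_i\|\ge e^{2l(L-\gamma/10)}$ and $\|A_i\|\le e^{l(L+o(1))}$. So \eqref{eq:AP} applies with $\mu=e^{l(L-3\gamma/10)}$.

By \eqref{eq:adm}, $z+il\omega$ and $z+i'l\omega$ are not $m$-related if $5\le|i-i'|\le p$. By Lemma \ref{lem:strings}, we therefore have $\|A_{i+1}A_i\|\ge e^{2l(L-\e/4)}$ for all but $10d$ indices $i$. Now \eqref{eq:AP} gives
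\[
\log\|M_n(z,V)\|\ge n(L-\e/2-o(1))-Cl.
\]
For small $\sigma$, this contradicts the singularity of $z$.
\end{proof}

\section{Double resonances}

\subsection{Continuation of a double resonance}\label{sec:cont}
Let $\cR(n,k,\e)$ be the compact set of $V\in\cK$ for which there is $z$, with $|\im z|\le Y$, such that both $z$ and $z+t+k\omega$ are $(n,\e)$-singular. Put $\e_1=\gamma/20$. Apply Lemma \ref{lem:conc} to both points. Then round the difference of the two resulting shifts towards zero to a multiple of $[\e_1m/C_0]$, using \eqref{eq:shift}. This shows that, for $m=2[\sigma(\e)n/2]$,
\begin{equation}\label{eq:cover}
\cR(n,k,\e)\text{ is covered by }C(\e)\text{ sets }\cR(m,k',\e_1)\text{ with }|k'-k|\le n.
\end{equation}

We now let $V$ vary along a complex line $V_\zeta=V+\zeta w$, where $\|w\|_{\cH_h}\le1$.

\begin{lemma}\label{lem:sub}
There are $\e_2,\rho_0,C>0$ with the following property. Let $n$ be a scale, $k\in\Z$ and $\rho\le\rho_0$, and suppose that $V_\zeta\in\cK$ for $|\zeta-\zeta_1|\le\rho$. Then there is a continuous subharmonic function $g$ on this disc such that $-C\le g\le0$ and
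\[
V_\zeta\in\cR(n,k,\e_1)\ \Longrightarrow\ g(\zeta)\le-1,\qquad\quad g(\zeta)\le-\tfrac17\ \Longrightarrow\ V_\zeta\in\cR(n,k,\e_2).
\]
\end{lemma}
\begin{proof}
Define, in this order,
\[
c_2=\tfrac12\min\big(\e_1/2,\ c_1(\e_1/2)\big),\qquad c_3=\frac{c_2\e_1}{2C_0},\qquad\e_2=\frac{c_3}{196d},\qquad\tau=\frac{\e_2}2.
\]
Cover $\cK$ by finitely many $\tau$-charts, and take $\rho_0$ so small that any disc as in the lemma lies in one of them. In that chart let $L_i=\tau+\sup_{\mathcal O\times[y_{i-1},y_i]}L$, and let $Z_i(\zeta)$ be the multiset of zeros of $\prod_\nu F_n^\nu(\cdot,V_\zeta)$ in $S_i$. Set
\[
U(z,\zeta)=\max\big(u_n(z,V_\zeta),\,u_n(z+t+k\omega,V_\zeta)\big),\qquad g(\zeta)=\frac1{c_3n}\sum_i\sum_{z\in Z_i(\zeta)}\big(U(z,\zeta)-L_i\big).
\]
No zero meets the boundary of $S_i$, so the number of terms is constant and $g$ is continuous. Off a discrete set of $\zeta$, the zeros are locally holomorphic in $\zeta$. As $U$ is plurisubharmonic, $g$ is subharmonic off this set, and hence everywhere. By \eqref{eq:count} there are at most $14dn$ terms, and by \eqref{eq:upper} each lies in $[-C,0]$. Thus $-C\le g\le0$.

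Suppose that $V_\zeta\in\cR(n,k,\e_1)$, and let $z$ be the corresponding point. For $0\le l\le\e_1n/(2C_0)$, both $z+l\omega$ and $z+l\omega+t+k\omega$ are $(n,\e_1/2)$-singular. Lemma \ref{lem:zero} gives a zero within $e^{-c_1n}$ of each $z+l\omega$, and these zeros are distinct by \eqref{eq:adm}. By \eqref{eq:pert}, $U-L_i\le-c_2$ at each of them. Hence $g(\zeta)\le-1$.

If $g(\zeta)\le-1/7$, then some zero $z$ satisfies $U(z,\zeta)\le L_i-2\e_2\le L(V_\zeta,\im z)-\e_2$. This means that $V_\zeta\in\cR(n,k,\e_2)$.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $\Omega\subset\C$ be open and connected, $I\subset\Omega$ a compact real interval, $\zeta_*\in\Omega$ and $\e>0$. There is $c>0$ such that the following holds eventually, for all lines with $V_\zeta\in\cK$ for $\zeta\in\Omega$. If
\[
\mes\{\zeta\in I:\ V_\zeta\in\cR(N,0,\e)\}\ge\exp(-K^c),
\]
then $V_{\zeta_*}\in\cR(n,k,\e_2)$ for some $n,k$ with
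\begin{equation}\label{eq:range}
NK^{-1/4}\le n\le N/2,\qquad|k|\le2N.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma\subset\Omega$ be the union of $I$ and a polygonal path from $I$ to $\zeta_*$. Fix $\rho\le\min(\rho_0,1)$ such that the closed $\rho$-neighborhood of $\Gamma$ lies in $\Omega$, and let $r_0$ be a small constant. For $\zeta_1\in\Gamma$ and $r\le r_0$, say that $B_r(\zeta_1)$ is \emph{charged at $(n,k)$} if
\[
S=\{\zeta\in\overline{B_r(\zeta_1)}:\ V_\zeta\in\cR(n,k,\e_1)\}
\]
has logarithmic capacity at least $r^3$. We recall from \cite[Chapter 5]{Ra} that a compact set of area $\pi a^2$ has capacity at least $a$, and that a compact subset of $\R$ of length $a$ has capacity at least $a/4$.

Suppose that $B_r(\zeta_1)$ is charged at $(n,k)$. Let $\mu$ be the equilibrium measure of $S$, and let $G(\zeta)=\int\log\frac{\rho}{2|\zeta-\zeta'|}\dd\mu(\zeta')$. By Frostman's theorem, $G\le3\log(1/r)$ everywhere. Moreover $G\le0$ on $\partial B_\rho(\zeta_1)$, and
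\[
G\ge\log\frac\rho{4\sqrt r}\ge\frac37\log\frac1r\qquad\text{on }B_{\sqrt r}(\zeta_1).
\]
Let $g$ be given by Lemma \ref{lem:sub}. The maximum principle in $B_\rho(\zeta_1)\setminus S$ gives $g\le-G/(3\log(1/r))$. Therefore
\begin{equation}\label{eq:spread}
V_\zeta\in\cR(n,k,\e_2)\qquad\text{for all }\zeta\in B_{\sqrt r}(\zeta_1).
\end{equation}
Now let $B_{r'}(\zeta_2)\subset B_{\sqrt r}(\zeta_1)$, with $\zeta_2\in\Gamma$ and $r'\le r_0$. By \eqref{eq:cover}, one of the sets $\cR(m,k',\e_1)$ occupies a fraction $1/C(\e_2)$ of the area of $B_{r'}(\zeta_2)$. If $r_0$ is small, this disc is therefore charged at $(m,k')$, where $m=2[\sigma(\e_2)n/2]$ and $|k'-k|\le n$.

To start the iteration, apply \eqref{eq:cover} to $\cR(N,0,\e)$. One of the resulting sets occupies a subset of $I$ of length at least $r:=\exp(-K^c)/C(\e)$. Some disc of radius $r$ centered in $I$ contains a part of it of length at least $r^2/C$, and is thus charged. Replace $r$ by $\min(\sqrt r,r_0)$ until the radius is $r_0$, and then move the center along $\Gamma$ to $\zeta_*$ in steps of length at most $r_0$.

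This takes at most $c\log_2K+C$ steps, each of which multiplies $n$ by a factor in $[\sigma(\e_2)/2,1/2]$. For small $c$, all the lengths stay above $NK^{-1/4}$, and $|k|\le N+N/2+\dots\le2N$. A final application of \eqref{eq:spread} ends the proof.
\end{proof}

Note that if $n,k$ satisfy \eqref{eq:range}, then the triples $(n,\sqrt K,t+k\omega)$ again form an admissible sequence, by \eqref{eq:b} and \eqref{eq:adm}.

\subsection{Proof of Theorem \ref{thm:DR}}
We first find $\cK$ and a compact interval $I$ centered at $E_0$ such that, for every $\e>0$ and some $c>0$, eventually
\begin{equation}\label{eq:Leb}
\int\mes\{E\in I:\ E-v\in\cR(N,0,\e)\}\dd\PP(v)\le\exp(-K^c).
\end{equation}

\emph{Case (a).} Shrink $\Omega$ so that $\cK=\{E-v:E\in\overline\Omega\}$ is a compact subset of $\cU_Y$, and let $I\subset\Omega$ be any compact interval. If \eqref{eq:Leb} fails, Lemma \ref{lem:cont} yields $n,k$ as in \eqref{eq:range} and a point $z$ such that $z$ and $z+t+k\omega$ are $(n,\e_2)$-singular for $E_*-v$. By Lemma \ref{lem:strings}, they are $n$-related. So $\|t+k'\omega\|<e^{-N/K}$ for some $|k'|\le3N$, contrary to \eqref{eq:adm}.

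\smallskip
\emph{Case (b).} We continue the resonance to a nearby trigonometric polynomial. Work in $\cH_{h/2}$. By \eqref{eq:min}, there are $Y<h/2$ and $0<a<1/2$ such that $\cU_Y$ contains the closed ball of radius $6a$ about $E_0-v_{\xi^0}$. Let $\cV$ be the compact set of all $v_\xi$ within distance $a$ of $v_{\xi^0}$, and let $\PP$ be supported within distance $a/2$. Choose a real trigonometric polynomial $f$ of minimal period one, with the same mean as $v_0$, such that $\|f-v_{\xi^0}\|\le a$. Put $I=[E_0-a,E_0+a]$ and
\[
\cK=\{E-f-\zeta(v-f):\ E\in\overline{B_a(E_0)},\ |\zeta|\le2,\ v\in\cV\}\subset\cU_Y.
\]

Let $I_1$ be the set of $E\in I$ such that $E-f\in\cR(n,k,\e_2)$ for some $n,k$ as in \eqref{eq:range}. By Lemma \ref{lem:split}, case (a) applies to $f$ on $I$, in a strip containing $|\im z|\le Y$. Using it for the triples $(n,\sqrt K,t+k\omega)$, we get $\mes I_1\le CN^2\exp(-K^c)$. For $E\in I\setminus I_1$ and $v\in\cV$, Lemma \ref{lem:cont} with $\Omega=B_2(0)$ and $\zeta_*=0$ gives
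\begin{equation}\label{eq:ray}
\mes\{s\in[0,1]:\ E-f-s(v-f)\in\cR(N,0,\e/2)\}\le\eta:=\exp(-K^c).
\end{equation}

Fix $E\in I\setminus I_1$, and let $\mathcal S$ be the event that $\|v_\xi-v_{\xi^0}\|\le a/2$ and $E-v_\xi\in\cR(N,0,\e)$. Define $T_s\xi$ by changing only the coordinates with $|k|\le N^2$, in such a way that $v_{T_s\xi}$ and $f+s(v_\xi-f)$ have the same Fourier coefficients up to order $N^2$. These two functions then differ by at most $e^{-cN^2}$ in $\cH_{h/2}$.

On the changed coordinates, $(T_s\xi)_k=s\xi_k+(1-s)\pi_k$, where the constants $\pi_k$ are $O(k^2)$ because $f-v_0\in\cH_h$. Hence the laws of $\xi$ and $T_s\xi$ differ by at most $CN^6(1-s)$ in total variation. If $1-s\le\sqrt\eta$ and $T_s\xi\in\mathcal S$, then $v_\xi\in\cV$, and by \eqref{eq:pert} $s$ belongs to the set in \eqref{eq:ray} for $v=v_\xi$. Averaging over $s\in[1-\sqrt\eta,1]$, we see that $\mathcal S$ has probability at most $CN^6\sqrt\eta$. Integration in $E$ gives \eqref{eq:Leb} with a smaller $c$, since $\log N=o(K^c)$ for every $c>0$.

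\smallskip
\emph{From Lebesgue measure to $\cN_v$.} Let $J$ lie in the interior of $I$. By \eqref{eq:cover}, it suffices to estimate $\cN_v(S_v)$, where
\[
S_v=\{E\in J:\ E-v\in\cR(n,k,\e_1)\},\qquad n=2[\sigma(\e)N/2],\quad|k|\le N.
\]
Apply \eqref{eq:Leb} to $(n,\sqrt K,t+k\omega)$ and $\e_2$, and use Markov's inequality. With $r=\exp(-K^c)$ and $c$ small, we find that outside a set of $\PP$-measure $r$,
\begin{equation}\label{eq:nointerval}
\mes\{E\in I:\ E-v\in\cR(n,k,\e_2)\}<r.
\end{equation}

Fix such a $v$. Cover $J$ by boundedly many discs $D=B_{\rho/2}(E_1)$, with $E_1\in J$ and $\rho$ a small constant. Let $g$ be the function of Lemma \ref{lem:sub} for $V_\zeta=\zeta-v$ on $B_\rho(E_1)$, and let $g_r(E)$ be its mean over $\partial B_r(E)$. If $g_r(E)\le-1/2$ for some $E\in D\cap J$, then the Poisson formula and $g\le0$ give $g\le-1/6$ on $B_{r/2}(E)$. This contradicts \eqref{eq:nointerval}. Hence, by Jensen's formula,
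\[
\frac12\le g_r(E)-g(E)=\int\log^+\frac r{|E-\zeta|}\dd\mu_g(\zeta)\qquad\text{for }E\in S_v\cap D,
\]
where $\mu_g$ is the Riesz measure of $g$. Since $g$ is bounded, $\mu_g(B_{3\rho/4}(E_1))\le C$. Integrating against $\cN_v$ and using Lemma \ref{lem:DOS}, we obtain $\cN_v(S_v\cap D)\le C(\log\frac1r)^{-c}\le K^{-c'}$. \qed

\section{Large deviation estimate}
It remains to prove Theorem \ref{thm:LDT}. We follow the decomposition of \cite[Sec.~5]{HS2}, but keep the length of the Fej\'er kernel in the resonant term.

Let $u=u_n(\cdot+iy,V)$ and $Q=[\delta n]$. Then $\hat u(0)\ge L(V,y)$. Since $u_n$ is bounded and subharmonic in a larger strip, $|\hat u(k)|\le C/|k|$, see \cite[Chapter 4]{Bo}. By \eqref{eq:shift}, $u$ is within $C_0\delta$ of
\[
\sum_{|l|<Q}\frac{Q-|l|}{Q^2}u(\theta+l\omega)=\hat u(0)+\sum_{k\ne0}\hat u(k)\Phi(k)e^{2\pi ik\theta},\qquad0\le\Phi(k)\le\min\big(1,(Q\|k\omega\|)^{-2}\big).
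\]
The modes $|k|>e^{\delta Q}$ have squared $L^2$ norm at most $Ce^{-\delta Q}$. Their sum therefore exceeds $\delta$ in modulus on a set of measure at most $e^{-\delta^2n/2}$, for large $n$. So it is enough to show that
\begin{equation}\label{eq:sum}
\sum_{1\le k\le e^{\delta Q}}\frac{\Phi(k)}k\le C(b(Q)+\delta)+o(1).
\end{equation}
Let $q\le Q<q'$ be consecutive denominators. Taking $k=q$ in the definition of $b(Q)$ gives $\log(q'/Q)\le q\,b(Q)$. We distinguish three ranges.

\emph{The range $k<q$.} By \eqref{eq:cf}, the points $k\omega$, $0\le k<q$, are $1/(2q)$-separated. Hence
\begin{equation}\label{eq:sep}
\sum_{0<k<q}(Q\|k\omega\|)^{-2}\le Cq^2/Q^2\le C.
\end{equation}
For any fixed $k_0$, this range contributes at most $\sum_{k\le k_0}\Phi(k)+C/k_0$. Its contribution is thus $o(1)$.

\emph{The range $q\le k\le q'/4$.} Write $k=\ell q+r$ with $0\le r<q$. Then $\ell/(2q')\le\|\ell q\omega\|\le1/(4q)$. If $r\ne0$, we have $\|k\omega\|\ge\|r\omega\|/2$. By \eqref{eq:sep}, these terms contribute at most
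\[
C\frac{q^2}{Q^2}\cdot\frac{\log q'}q\le C\frac{\log q'}Q\le Cb(Q)+o(1).
\]
The multiples of $q$ contribute at most
\[
\sum_{\ell\ge1}\frac1{\ell q}\min\Big(1,\Big(\frac{2q'}{Q\ell}\Big)^2\Big)\le\frac{\log(q'/Q)+C}q\le b(Q)+o(1).
\]

\emph{The range $k>q'/4$.} In each block $iq'/4<k\le(i+1)q'/4$, the points $k\omega$ are $1/(2q')$-separated, so the sum of $\Phi(k)$ over the block is at most $Cq'/Q$. The blocks with $1\le i\le4e^{\delta Q}$ therefore contribute at most $C(\delta Q+1)/Q$.

Adding the three ranges gives \eqref{eq:sum}. \qed

\end{document}
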